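# Tameness and a thick–thin decomposition for properly convex projective manifolds of finite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every properly convex real projective orbifold of finite volume is the interior of a compact orbifold with boundary. If the domain is not a join, the volume has a positive lower bound depending only on the dimension. It also bounds linearly the number of generators and, for manifolds, the Betti numbers. For these manifolds we obtain a thick–thin decomposition and show that volume at most $v$ allows at most $v^{Cv}$ diffeomorphism types of open thick parts. This removes strict convexity from theorems of Cooper, Long and Tillmann.

## 1. Introduction

Let $n\ge2$ and $V=\mathbb R^{n+1}$. Let $\mathcal C\subset V$ be an open convex cone whose closure contains no line, and put $\Omega=\mathbb P(\mathcal C)$. Let $\Gamma$ be a discrete group of matrices of determinant $\pm1$ preserving $\mathcal C$. The *properly convex orbifold* $M=\Omega/\Gamma$ carries the Hilbert metric $d$ and its Hausdorff measure. It is a manifold if $\Gamma$ is torsion-free. We call $\Omega$ a *join* if $\mathcal C$ is a nontrivial direct sum of cones. The letter $C$ denotes positive constants depending only on $n$.

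### Known results

Cooper, Long and Tillmann [CLT] and Crampon and Marquis [CM1] proved a Margulis lemma for all $\Omega$. For **strictly convex** $\Omega$, Theorems 0.2, 0.4 and 0.9 of [CLT] give:

- a thick–thin decomposition;
- tameness in finite volume (see also [CM2]);
- finiteness of the number of topological types of thick parts, given a volume bound.

Their proofs use the fact that the maximal virtually nilpotent subgroups partition $\Gamma\setminus\{1\}$. This fails without strict convexity. The general finiteness result [CLT, 0.10] requires a closed manifold, a diameter bound and a given thick point.

Without strict convexity, Marquis [M] proved tameness in dimension two. Fléchelles and Hwang [FH] characterised the reflection groups of finite covolume. Their introduction surveys the non-strictly convex finite-volume examples, which exist in every dimension $n\ge3$ and can have non-hyperbolic cusps.

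Tamburelli [T] recently proved that a closed manifold whose domain is not a join has positive simplicial volume. For closed manifolds, Theorem B(1) below can also be deduced from this and Gromov's isolation theorem. To my knowledge, in dimension $n\ge3$ it was not known whether finite covolume implies that $\Gamma$ is finitely generated.

### New results

**Throughout, $\operatorname{vol}M<\infty$.** Nothing is assumed about $\partial\Omega$, the ends of $M$, or finite generation.

**Theorem A.** *$M$ is diffeomorphic to the interior of a compact orbifold with boundary, and $\Gamma$ is finitely presented.*

**Theorem B.** *Suppose $\Omega$ is not a join. Then:*

1. *$\operatorname{vol}M\ge 1/C$.*
2. *$\Gamma$ is generated by at most $C\operatorname{vol}M$ elements.*
3. *If $\Gamma$ is torsion-free, then $\sum_i\dim H_i(M;\mathbb F)\le C\operatorname{vol}M$ for every field $\mathbb F$.*

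**Theorem C.** *There is $\varepsilon=\varepsilon(n)>0$, smaller than the Margulis constant, with the following property. Suppose $\Gamma$ is torsion-free and $\Omega$ is not a join. Then $M$ contains a canonical closed set $\Sigma$, a union of at most $C\operatorname{vol}M$ properly immersed submanifolds of positive codimension. Each is covered by a linear section of $\Omega$ that is a join. Moreover:*

1. *$M\setminus\Sigma=N\cup_{\partial N}(\partial N\times[0,\infty))$ for a nonempty compact smooth submanifold $N$. The injectivity radius is at least $1/C$ on $N$ and less than $\varepsilon/2$ on $M\setminus N$.*
2. *For $v\ge2$, the manifolds $M\setminus\Sigma$ with $\operatorname{vol}M\le v$ fall into at most $v^{Cv}$ diffeomorphism types.*

**Corollary D.** *The convex hull of every $\Gamma$-orbit in $\Omega$ is $\Omega$. If $\Gamma$ acts strongly irreducibly on $V$, then $\Omega$ is the only $\Gamma$-invariant properly convex domain.*

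Uniqueness of the invariant domain in finite covolume is stated as open in [FH, §1].

Joins must be excluded from Theorems B and C, since a closed properly convex manifold times a circle has structures of arbitrarily small volume [CLT]. In the strictly convex case $\Sigma$ consists of short closed geodesics. Hyperbolic Dehn filling shows that it must be removed in C(2) when $n=3$. For $n\ge4$ the bound $v^{Cv}$ is sharp up to $C$: apply the construction of [BGLM] to covers of a closed hyperbolic manifold of large injectivity radius. We do not classify the ends, and we do not claim finiteness for $M$ itself.

### Method

The outline follows Gromov's treatment of analytic manifolds of nonpositive curvature [BGS] and Gelander's treatment of lattices [G]. One sums functions of displacements, then counts critical sets by pushing them into larger strata.

Hilbert displacement functions need be neither convex nor analytic, so we use different tools. Positive linear combinations of elements of $\Gamma$ do not increase distances, and they generate our flow. A "defect" function (§3) gives strict monotonicity. A recurrence argument (§4) produces positive linear projections onto the critical strata. For cocompact and convex cocompact groups, related splittings are due to Vey [V] and Islam–Zimmer [IZ].

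## 2. Short elements

We use the same letter for a point of $\Omega$ and a vector of $\mathcal C$ above it. Write $v\le w$ if $w-v\in\overline{\mathcal C}$. Birkhoff's formula for the Hilbert metric is
$$d(x,y)=\min\{\log(\beta/\alpha):\alpha>0,\ \alpha x\le y\le\beta x\}.$$
Put $d_\gamma(x)=d(x,\gamma x)$. This function is $2$-Lipschitz. Since $\Gamma$ acts properly, for each $R$ the sets $\{d_\gamma\le R\}$ form a locally finite family.

A linear map $L$ is *positive* if $L\overline{\mathcal C}\subset\overline{\mathcal C}$, and *admissible* if $L\mathcal C\subset\mathcal C$. A positive map sending one point of $\mathcal C$ into $\mathcal C$ is admissible. Admissible maps are $1$-Lipschitz on $\Omega$, so
$$d_\gamma(Lx)\le d_\gamma(x)\quad\text{if $L$ is admissible and commutes with $\gamma$.}\tag{1}$$

Let $\mathcal C^*$ be the closed cone of functionals that are nonnegative on $\mathcal C$. Its nonzero elements are strictly positive on $\mathcal C$. We use four standard facts.

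- **(PF)** If $\gamma\in\Gamma$ maps a nonzero closed convex subcone of $\mathcal C^*$ into itself, that subcone contains an eigenfunctional of $\gamma$. This follows from Brouwer's theorem.
- **(Be)** Every $x\in\Omega$ has a *Benzécri chart*: a unimodular change of coordinates taking $x$ to the origin of $\mathbb R^n$ and $\Omega$ to a domain between the Euclidean balls of radii $1$ and $C$. Hence Hilbert balls of a fixed radius, which are convex, are uniformly bi-Lipschitz to Euclidean balls. They satisfy uniform volume and packing bounds [CLT, §§1, 6].
- **(Za)** $GL(V)$ has an identity neighbourhood whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup [R, Theorem 8.16]. By Lie's theorem, commutators in such a subgroup are unipotent.
- **(Pr)** Let $(X_i)$ be a locally finite family of closed subsets of $\Omega$, indexed equivariantly by a $\Gamma$-set. Then $X_i/\operatorname{Stab}(i)\to M$ is proper.

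For $x\in\mathcal C$ define the norm $\|v\|_x=\min\{t:-tx\le v\le tx\}$. A positive map has operator norm $\|L\|_x=\|Lx\|_x$. If $\gamma\in\Gamma$ and $\alpha x\le\gamma x\le\beta x$, then $|\det\gamma|=1$ forces $\alpha\le1\le\beta$. Thus
$$e^{-d_\gamma(x)}x\le\gamma x\le e^{d_\gamma(x)}x,\qquad\|\gamma^{\pm1}\|_x\le e^{d_\gamma(x)}.\tag{2}$$
In particular, a nontrivial unipotent element fixes no point of $\Omega$. In the other direction, $\|\gamma x-x\|_x\le t\le\frac12$ implies $d_\gamma(x)\le3t$.

For $0<\varepsilon<1/100$, put $r=\varepsilon/100$ and $\theta=\varepsilon/(1000n)$, and define
$$\Delta=\{\gamma\in\Gamma\setminus\{1\}:|\mu-1|<\theta\text{ for every complex eigenvalue $\mu$ of }\gamma\}.$$
This set is invariant under conjugation and contains all nontrivial unipotent elements of $\Gamma$.

**Lemma 1.** *If $\varepsilon$ is small enough in terms of $n$, the following hold at every $x$.*

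*(a) The elements $a\in\Delta$ with $d_a(x)\le2\varepsilon$ generate a nilpotent group. For two such elements, $[a,b]=a^{-1}b^{-1}ab$ is unipotent and $d_{[a,b]}(x)<\varepsilon/4$.*

*(b) The set $\{g\in\Gamma:d_g(x)\le2\}$ splits into at most $C$ classes such that distinct $g,g'$ in one class satisfy $g^{-1}g'\in\Delta$ and $d_{g^{-1}g'}(x)<\varepsilon/4$.*

*Proof.* By John's theorem, choose coordinates in which $\|\cdot\|_x$ is within a factor $\sqrt{n+1}$ of the Euclidean norm.

As $\varepsilon\to0$, the elements in (a) tend to $1$ uniformly in $\Omega,\Gamma,x$. Indeed, by (2), any limit has bounded powers, and all its eigenvalues are $1$. So for small $\varepsilon$, (Za) applies and $\|a-1\|_x\le10^{-3}$. Also $\|ax-x\|_x\le3\varepsilon$. The identity
$$ab-ba=(a-1)(b-1)-(b-1)(a-1)$$
gives $\|[a,b]x-x\|_x\le 6\cdot10^{-3}e^{4\varepsilon}\varepsilon<\varepsilon/100$. This proves (a).

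By (2), the elements in (b) lie in a fixed compact subset of $GL(V)$. Partition it into finitely many pieces on each of which $\|g^{-1}g'-1\|_x<\theta$. ∎

Fix such an $\varepsilon$, smaller than the Margulis constant, and put
$$\nu(x)=\#\{\gamma\in\Delta:d_\gamma(x)<\varepsilon/2\}.$$

**Lemma 2.** *At most $C(1+\nu(x))$ elements of $\Gamma$ move $x$ by at most $2$. For $\rho\le1$, the $\rho$-ball about the image of $x$ in $M$ has volume at least $c(n,\rho)/(1+\nu(x))$, where $c(n,\rho)>0$. Each set $\{\nu\le k\}$ has relatively compact image in $M$. If $\Gamma$ is torsion-free and $\nu(x)=0$, the injectivity radius at $x$ is at least $1/C$.*

*Proof.* Each class in Lemma 1(b) has at most $1+\nu(x)$ elements. This bounds the multiplicity of $B(x,\rho)\to M$, so (Be) gives the volume estimate. Since $\operatorname{vol}M<\infty$, the image of $\{\nu\le k\}$ is bounded, hence relatively compact. Finally, an element $g$ of infinite order has at least $2/d_g(x)$ powers moving $x$ by at most $2$. ∎

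## 3. The defect

Fix $\gamma\in\Gamma$. For $\lambda>0$ put
$$D_\lambda=\overline{\mathcal C}\cap\ker(\gamma-\lambda),\qquad W_\lambda=\operatorname{span}D_\lambda,\qquad D^*_\lambda=\{\phi\in\mathcal C^*:\phi\gamma=\lambda\phi\}.$$
Let $\Lambda=\{\lambda:D_\lambda^*\ne\{0\}\}$, which is nonempty by (PF). Define the closed, possibly empty, subset
$$Y_\gamma=\mathbb P\Big(\mathcal C\cap\sum_{\lambda\in\Lambda}D_\lambda\Big)\subset\Omega.$$
On $Y_\gamma$ we have $(\min\Lambda)x\le\gamma x\le(\max\Lambda)x$. Therefore, for $\gamma\in\Delta$,
$$d_\gamma\le3\theta\text{ on }Y_\gamma,\qquad Y_\gamma=\emptyset\text{ if $\gamma$ is unipotent.}\tag{3}$$

In the space of real polynomials of degree at most $n+1$, consider the open convex sets
$$O_x=\{p:p(\gamma)x\in\mathcal C\},\qquad O=\{p:p(\lambda)>0\text{ for all }\lambda\in\Lambda\}.$$
Both contain $1$. Applying eigenfunctionals shows that $O_x\subset O$. The *defect* $m_\gamma(x)\in[0,1]$ is the standard Gaussian measure of $O\setminus O_x$. It satisfies $m_{g\gamma g^{-1}}(gx)=m_\gamma(x)$.

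**Lemma 3.** *The function $m_\gamma$ is continuous and vanishes exactly on $Y_\gamma$. If $L$ is admissible and commutes with $\gamma$, then $m_\gamma(Lx)\le m_\gamma(x)$. The inequality is strict if $x\notin Y_\gamma$ and $L-e^{c\gamma}$ is positive for some $c>0$.*

*Proof.* Adding small positive constants to polynomials shows that $\overline{O_x}=\{p:p(\gamma)x\ge0\}$. Thus, if $x_k\to x$, the indicator of $O_{x_k}$ converges to that of $O_x$ off the null set $\partial O_x$. This proves continuity.

Distinct nested open convex sets have different Gaussian measures. So $m_\gamma(x)=0$ if and only if $O_x=O$. If $x\in Y_\gamma$ and $p\in O$, then $p(\gamma)x\ge(\min_\Lambda p)x$, so $O_x=O$.

Conversely, suppose $O_x=O$. Then $p(\gamma)x\ge0$ whenever $p\ge0$ on $\Lambda$. Hence $p(\gamma)x=0$ whenever $p$ vanishes on $\Lambda$. The Lagrange polynomials $e_\lambda$ of $\Lambda$ therefore satisfy $e_\lambda(\gamma)x\in D_\lambda$. These vectors sum to $x$, so $x\in Y_\gamma$.

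Monotonicity follows from $O_x\subset O_{Lx}$. For strictness, let $x\notin Y_\gamma$. Since $O$ is connected, there is $p\in O\cap\partial O_x$. Put $w=p(\gamma)x\ge0$. We claim that $e^{c\gamma}w\in\mathcal C$.

Otherwise some nonzero $\phi\in\mathcal C^*$ kills $e^{c\gamma}w$, and hence kills $\gamma^kw$ for every $k\ge0$. By (PF), the cone of such functionals contains an eigenfunctional $\phi$, with eigenvalue $\lambda\in\Lambda$. Then $0=\phi(w)=p(\lambda)\phi(x)>0$, a contradiction.

Thus $Lw\ge e^{c\gamma}w\in\mathcal C$, and $p\in O_{Lx}\setminus O_x$. ∎

## 4. Positive projections

Call $\gamma\in\Delta$ *split* if $Y_\gamma\ne\emptyset$ and, for each $\lambda\in\Lambda$, there is a positive projection $\pi_\lambda$ of $V$ onto $W_\lambda$ such that
$$\pi_\lambda\gamma=\lambda\pi_\lambda,\qquad\phi\pi_\lambda=\phi\quad\text{for all }\phi\in D_\lambda^*.$$
Let $\mathcal S\subset\Delta$ be the set of split elements. It is invariant under conjugation.

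**Proposition 4.** *Let $\gamma\in\Delta$ and $x\in Y_\gamma$. Suppose $d_u(x)\ge\varepsilon$ for every nontrivial unipotent $u\in\Gamma$. Then $\gamma$ is split.*

*Proof.* Let $Z$ be the centraliser of $\gamma$ in $\Gamma$. Let $J$ be the interior of $\bigoplus_\Lambda D_\lambda$ in $W=\bigoplus_\Lambda W_\lambda$. Then $J\subset\mathcal C$, and $\mathbb P(J)$ is open and dense in $Y_\gamma$.

Let $T$ be the group of maps of $W$ that act on each $W_\lambda$ by a positive scalar. The groups $T$ and $Z$ commute on $W$, and both preserve $Y_\gamma$ and $\mathbb P(J)$.

Let $\mathcal P$ be the set of maps $e^{q(\gamma)}$, where $q$ is a polynomial with nonnegative coefficients. These maps are admissible, commute with $Z$, and restrict to elements of $T$. By interpolation, each element of $T$ is the restriction of $a^{-1}a'$ for some $a,a'\in\mathcal P$.

*Step 1: $\nu$ is bounded on a backward orbit.* Consider the closed set
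$$E=\{y\in Y_\gamma:d_u(y)\ge\varepsilon/2\text{ for every nontrivial unipotent }u\in\Gamma\}.$$
If $y\in E$, Lemma 1(a) shows that every $\delta\in\Delta$ with $d_\delta(y)\le\varepsilon$ lies in $Z$.

Let $y\in E$ and $y_t=e^{-tq(\gamma)}y\in Y_\gamma$, where $t\ge0$ is so small that $d(y,y_t)\le\varepsilon/4$. Let $u\neq1$ be unipotent. If $d_u(y)\le\varepsilon$, then $u\in Z$, so $d_u(y_t)\ge d_u(y)$ by (1). Otherwise $d_u(y_t)\ge\varepsilon/2$ by the Lipschitz bound. Thus $y_t\in E$. Since $E$ is closed, this holds for all $t\ge0$.

Choose $x_0\in\mathbb P(J)\cap E$ near $x$, and let $a\in\mathcal P$. Then $a^{-1}x_0\in E$, so every element counted by $\nu(a^{-1}x_0)$ lies in $Z$. By (1), $\nu(a^{-1}x_0)\le\nu(x_0)$.

*Step 2: recurrence.* By Lemma 2 and (Pr), $\mathcal P^{-1}x_0$ has relatively compact image in $Y_\gamma/Z$. Each $a\in\mathcal P$ is $1$-Lipschitz and preserves the closed set $Y_\gamma\setminus\mathbb P(J)$. So $a^{-1}x_0$ is at least as far from that set as $x_0$ is. Hence $\mathcal P^{-1}x_0$ has relatively compact image even in $\mathbb P(J)/Z$.

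Let $d_J$ be the Hilbert metric of $\mathbb P(J)$. We have shown that there are $R_0$ and $g_a\in Z$ with $d_J(g_ax_0,a^{-1}x_0)\le R_0$ for all $a\in\mathcal P$. The actions of $T$ and $Z$ commute and preserve $d_J$. So for $t=a^{-1}a'\in T$, the element $z=g_ag_{a'}^{-1}\in Z$ satisfies
$$d_J(zx_0,tx_0)\le2R_0.$$

*Step 3: the projection.* Write $x_0=\sum x_\mu$, with $x_\mu$ in the relative interior of $D_\mu$, and fix $\lambda\in\Lambda$. Apply Step 2 to the element of $T$ that equals $1$ on $W_\lambda$ and $1/k$ on the other summands. We obtain positive multiples $L_k$ of elements of $Z$, and $R$ independent of $k$, such that
$$R^{-1}x_\lambda\le L_kx_\lambda\le Rx_\lambda,\qquad0\le L_kx_\mu\le(R/k)x_\mu\quad(\mu\ne\lambda).$$
Thus $\|L_k\|_{x_0}\le R$, and the maps $L_k^{-1}|_{W_\lambda}$ are bounded. Pass to a subsequence with $L_k\to L$. The limit is positive, commutes with $\gamma$, and restricts on $W_\lambda$ to an automorphism $L_0$ of the cone $D_\lambda$. Since $Lx_0\le Rx_\lambda$, its image lies in
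$$F=\{w:-tx_\lambda\le w\le tx_\lambda\text{ for some }t\}.$$

The map $\gamma/\lambda$ preserves the norm that $x_\lambda$ defines on $F$. The Cesàro means of its powers therefore converge to a projection $Q$ of $F$ onto $F\cap\ker(\gamma-\lambda)=W_\lambda$. This projection preserves positivity and satisfies $Q\gamma=\lambda Q$. So
$$\pi_\lambda=L_0^{-1}QL$$
is a positive projection onto $W_\lambda$ with $\pi_\lambda\gamma=\lambda\pi_\lambda$.

Finally, let $\phi\in D_\lambda^*$. The functionals $\phi L_k^{-1}\in D_\lambda^*$ are bounded, since
$$\phi(L_k^{-1}x_0)=\phi(L_k^{-1}x_\lambda)\le R\phi(x_\lambda).$$
A subsequential limit $\phi'\in D_\lambda^*$ satisfies $\phi=\phi'L$, and $\phi'Q=\phi'$ on $F$. Hence $\phi\pi_\lambda=\phi'QL=\phi'L=\phi$. ∎

For $\gamma\in\mathcal S$, put $\pi_\gamma=\sum_{\lambda\in\Lambda}\pi_\lambda$.

**Lemma 5.** *Let $\gamma\in\mathcal S$.*

*(a) The $\pi_\lambda$ are unique, and they commute with every positive map that commutes with $\gamma$.*

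*(b) $\pi_\gamma$ is an admissible projection and $Y_\gamma=\Omega\cap\mathbb P(\operatorname{im}\pi_\gamma)$. Every eigenfunctional $\phi\in\mathcal C^*$ of $\gamma$ satisfies $\phi\pi_\gamma=\phi$.*

*(c) If $\delta\in\Delta$ and $d_\gamma(x),d_\delta(x)\le2\varepsilon$ for some $x$, then $\gamma$ and $\delta$ commute.*

*Proof.* (a) For every $\phi\in\mathcal C^*$ we have $\phi\pi_\lambda\in D^*_\lambda$. With the defining property, this gives $\ker\pi_\lambda=\bigcap_{\phi\in D_\lambda^*}\ker\phi$. A positive map commuting with $\gamma$ preserves $D_\lambda$ and $D_\lambda^*$. So it preserves the image and the kernel of $\pi_\lambda$.

(b) The relation $\pi_\lambda\gamma=\lambda\pi_\lambda$ shows that $\pi_\lambda$ kills $W_\mu$ for $\mu\ne\lambda$. So $\pi_\gamma$ is a positive projection. It fixes the vectors above $Y_\gamma$, hence is admissible. If $y\in\mathcal C\cap\operatorname{im}\pi_\gamma$, then $y=\sum\pi_\lambda y\in\sum D_\lambda$. The last assertion follows from the definition, since $D^*_\lambda$ kills $W_\mu$ for $\mu\ne\lambda$.

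(c) Suppose not, and let $z$ be the last nontrivial term of the sequence $[\gamma,\delta],[\gamma,[\gamma,\delta]],\dots$. By Lemma 1(a) it exists and is unipotent. It commutes with $\gamma$. The element $\gamma'=\gamma z$ is conjugate to $\gamma$, hence split.

Applying (a) twice shows that the projections of $\gamma$ commute with those of $\gamma'$. So $y=\pi_\gamma\pi_{\gamma'}x\in\mathcal C$ is a sum of common eigenvectors of $\gamma$ and $\gamma'$. These are eigenvectors of the unipotent $z$. Thus $zy=y$, which is impossible. ∎

## 5. Strata and the critical set

A *stratum* is $\Omega$ itself or a nonempty intersection of sets $Y_\gamma$ with $\gamma\in\mathcal S$. For a stratum $Y$, let $\Gamma_Y$ be its stabiliser and put $\mathcal S_Y=\{\gamma\in\mathcal S:Y\subset Y_\gamma\}$. By (3) and Lemma 5, this set is finite and commutative, and
$$Y=\Omega\cap\mathbb P(\operatorname{im}\pi_Y),\qquad\text{where }\pi_Y=\prod_{\gamma\in\mathcal S_Y}\pi_\gamma.$$

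For any $x$, the projections $\pi_\gamma$ with $\gamma\in\mathcal S$ and $d_\gamma(x)\le2\varepsilon$ commute, so they are simultaneously diagonalisable. Their products, including the identity, therefore form a set $\Pi(x)$ with at most $2^{n+1}$ elements. In particular, at most $2^{n+1}$ strata meet any ball of radius $r$.

Define
$$Y^\circ=Y\setminus\bigcup_{\gamma\in\mathcal S\setminus\mathcal S_Y}Y_\gamma,\qquad K_Y=\{x\in Y:d_\gamma(x)\ge\varepsilon\text{ for all }\gamma\in\Delta\setminus\mathcal S_Y\}.$$
Each $Y^\circ$ is open and dense in $Y$, and these sets partition $\Omega$. By (3), the $9r$-neighbourhood of $K_Y$ in $Y$ lies in $Y^\circ$. The *critical set* is $K=\bigcup_YK_Y$.

**Proposition 6.** *If $k$ balls of radius $r$ cover $K_\Omega/\Gamma$, then $Ck$ such balls cover $K/\Gamma$. In particular, $K/\Gamma$ is relatively compact.*

*Proof.* Let $x\in K_Y$ with $Y\ne\Omega$. Choose a minimal stratum $Y'$ strictly containing $Y$, and put $S=\mathcal S_Y\setminus\mathcal S_{Y'}$, a nonempty finite set. For each $\gamma\in S$, minimality gives $Y'\cap Y_\gamma=Y$. Commuting projections with the same image are equal, so
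$$\pi_\gamma\pi_{Y'}=\pi_Y\qquad(\gamma\in S).$$

Choose $0\ne w\in\operatorname{im}\pi_{Y'}\cap\ker\pi_Y$, with sign and scale such that $p=x+w\in\partial\mathcal C$. For $0\le t<1$, the point $x_t=x+tw$ lies in $Y'$ and $\pi_Yx_t=x$.

We claim that $d_\gamma(x_t)\to\infty$ as $t\to1$, for every $\gamma\in S$. Otherwise (2) gives $R^{-1}p\le\gamma p\le Rp$ for some $R$. Then $\gamma$ preserves the nonzero cone $\{\phi\in\mathcal C^*:\phi(p)=0\}$. By (PF), this cone contains an eigenfunctional $\phi$. But $\phi(p)=\phi(\pi_\gamma p)=\phi(x)>0$, a contradiction.

By (3) and continuity, there is therefore $y=x_t$ with $\min_{\gamma\in S}d_\gamma(y)=\varepsilon$. Let $\gamma_0$ attain the minimum. Then $\pi_Y=\pi_{\gamma_0}\pi_{Y'}\in\Pi(y)$.

Suppose $\delta\in\Delta$ and $d_\delta(y)<\varepsilon$. By Lemma 5, $\delta$ commutes with $\gamma_0$ and with $\mathcal S_{Y'}$, hence with $\pi_Y$. By (1), $d_\delta(x)\le d_\delta(y)<\varepsilon$, so $\delta\in\mathcal S_Y$. The choice of $y$ excludes $\delta\in S$. Thus $\delta\in\mathcal S_{Y'}$, and we conclude that $y\in K_{Y'}$.

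Now let $K^j$ be the union of the $K_Y$ with $\operatorname{codim}Y\le j$. Suppose the $\Gamma$-translates of some balls $B(y_i,r)$ cover $K^j$. We have shown that each point of $K^{j+1}$ has a translate $\pi y$ with $y\in B(y_i,r)$, where $\pi$ is a product of projections $\pi_\gamma$ with $d_\gamma(y)\le\varepsilon$. Then $\pi\in\Pi(y_i)$ and $\pi y\in B(\pi y_i,r)$. So $K^{j+1}$ needs at most $2^{n+1}$ times as many balls. Induct on $j\le n$.

A finite $k$ exists by Lemma 2, since $\nu\le|\mathcal S_\Omega|$ on $K_\Omega$. ∎

## 6. The flow

For $z\in\Delta$, define
$$G_z=\{x:d_z(x)<\varepsilon,\text{ and $z$ commutes with every $\gamma\in\Delta$ with }d_\gamma(x)\le\varepsilon\}.$$
These sets are open and form a locally finite family.

**Lemma 7.** *If $x\notin K$, then $x\in G_z\setminus Y_z$ for some $z\in\Delta$.*

*Proof.* Let $S=\{\gamma\in\Delta:d_\gamma(x)\le\varepsilon\}$. If $S$ is not commutative, take a nontrivial iterated commutator $z$ of elements of $S$ of maximal length. By Lemma 1(a), $z$ is unipotent and $x\in G_z$. By (3), $Y_z=\emptyset$.

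If $S$ is commutative, then $x\in G_z$ for every $z\in\Delta$ with $d_z(x)<\varepsilon$. Suppose $x\in Y_z$ for all these $z$. Then none of them is unipotent, so all are split by Proposition 4. This gives $x\in K_Y$ for the stratum with $x\in Y^\circ$, a contradiction. ∎

Choose smooth functions $f_z\ge0$ with $\{f_z>0\}=G_z$ and $f_{gzg^{-1}}(gx)=f_z(x)$. This is possible because the centraliser of $z$ acts properly and preserves $G_z$. Dividing by $1+\sum f_z$, we may assume $\sum f_z\le1$. Put
$$H(x)=\sum_{z\in\Delta}f_z(x)\,z\in\operatorname{End}(V).$$
The equation $\dot x=H(x)x$ defines a smooth $\Gamma$-invariant vector field on $\Omega$. Its speed is bounded by (2), so it has a complete flow $\Phi_t$.

Along a trajectory, $\Phi_tx=L(t)x$, where $L'(t)=H(\Phi_tx)L(t)$ and $L(0)=1$. For $t\ge0$, expanding $L(t)$ in iterated integrals shows the following.

- $L(t)-1$ is a limit of nonnegative combinations of elements of $\Gamma$. In particular, $L(t)$ is admissible.
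- If $\gamma\in\Delta$ and $d_\gamma\le\varepsilon$ on the trajectory up to time $t$, then $L(t)$ commutes with $\gamma$.
- If $f_z\ge c$ on the trajectory up to time $t$, then $L(t)-e^{ctz}$ is positive.

Together with (1) and Lemma 3, this gives:

**(Mon)** *If $\gamma\in\Delta$ and $d_\gamma(x)<\varepsilon$, then $d_\gamma$ and $m_\gamma$ are nonincreasing along the forward trajectory of $x$. If $x\in G_z\setminus Y_z$, then $m_z(\Phi_tx)<m_z(x)$ for all $t>0$.*

If $\gamma\in\mathcal S$ and $x\in Y_\gamma$, then $H(x)$ commutes with $\gamma$ and hence with $\pi_\gamma$. So the vector field is tangent to the closed submanifold $Y_\gamma$. The flow therefore preserves every $Y^\circ$, in both time directions.

**Lemma 8.** *Let a discrete group $G$ act smoothly and properly on a manifold $X$, commuting with a complete smooth flow $\Phi$. Let $h:X\to[0,\infty)$ be continuous, $G$-invariant, proper on $X/G$, and nondecreasing along the flow. Suppose $h(\Phi_tx)>h(x)$ whenever $t>0$ and $h(x)>a$.*

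*Then for $a<b<c$ there is a closed, invariant, smooth codimension-zero submanifold $N$ with*
$$\{h\le b\}\subset\operatorname{int}N,\qquad N\subset\{h<c\},$$
*such that the flow identifies $X\setminus\operatorname{int}N$ with $\partial N\times[0,\infty)$.*

We call such an $N$ a *core*. The quotient $N/G$ is compact.

*Proof.* Let $E$ be the union of the trajectories meeting $\{h>a\}$. It is open. On the preimage of a compact interval in $(a,\infty)$, the function $h\circ\Phi_1-h$ has a positive lower bound. So each trajectory in $E$ crosses each level greater than $a$ exactly once. By strict monotonicity, the crossing time depends continuously on the starting point.

The flow on $E$ is thus free and proper, and $E\to E/\mathbb R$ is a smooth principal $\mathbb R$-bundle. The group $G$ acts properly on the base, which is equivariantly homeomorphic to $\{h=b\}$. The levels $b$ and $c$ are continuous sections. Averaging local smooth sections with an equivariant partition of unity gives an equivariant smooth section strictly between them. Let $N$ be the complement in $X$ of the points strictly after this section. ∎

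**Proof of Theorem A.** Writing $t_+=\max(t,0)$, define
$$\psi=\sum_{\gamma\in\Delta}\frac{(\varepsilon-d_\gamma)_+}{1+m_\gamma}.$$
This function is continuous and $\Gamma$-invariant. Since $\psi\ge\varepsilon\nu/4$, it is proper on $M$. By (Mon) and Lemma 7, it is nondecreasing along the flow and strictly increasing off $K$. By Proposition 6, it is bounded on $K$.

Lemma 8 gives a core $N\subset\Omega$. So $M$ is the compact orbifold $N/\Gamma$ with an open collar attached, and is diffeomorphic to its interior. The manifold $N$ is contractible and $\Gamma$ acts on it properly and cocompactly. Hence $\Gamma$ is finitely presented. ∎

**Proof of Corollary D.** Let $X\subset\Omega$ be nonempty, convex and invariant. For $t\ge0$, the maps $L(t)$ preserve the closed cone over $X$ and are $1$-Lipschitz. So $d(\cdot,X)$ is nonincreasing along the flow. Every point lies on the forward trajectory of a point of the core $N$. Hence $d(\cdot,X)<R$ on $\Omega$ for some $R$.

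Let $x_k\in\mathcal C$ converge to a vector $p$ spanning an extreme ray of $\overline{\mathcal C}$. Choose vectors $y_k$ above $X$ with $x_k\le y_k\le e^Rx_k$. Any limit of the $y_k$ is a positive multiple of $p$. Thus $\overline X$ contains every extreme point of $\overline\Omega$, and $X=\Omega$.

If $\Gamma$ is strongly irreducible, it has a smallest invariant properly convex domain [B, Proposition 3.1]. By the above this is $\Omega$. So any invariant properly convex domain $\Omega'$ contains $\Omega$, and the dual domains satisfy $(\Omega')^*\subset\Omega^*$. Since $\Omega^*/\Gamma$ has finite volume [CLT, 6.7], the first part gives equality. ∎

## 7. Proof of Theorem B

From now on $\Omega$ is not a join. Then $\mathcal S_\Omega=\emptyset$. Indeed, $Y_\gamma=\Omega$ gives $\overline{\mathcal C}=\bigoplus D_\lambda$, and there are at least two nonzero summands if $\gamma\ne1$. So $\nu=0$ on $K_\Omega$. By Lemma 2 and Proposition 6, at most $C\operatorname{vol}M$ balls of radius $r$ cover $K/\Gamma$.

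### Cores of strata

On $Y^\circ$, define
$$h_Y=\sum_{\gamma\in\Delta\setminus\mathcal S}\frac{(\varepsilon-d_\gamma)_+}{1+m_\gamma}+\sum_{\gamma\in\mathcal S\setminus\mathcal S_Y}\frac{(\varepsilon-d_\gamma)_+}{m_\gamma}.$$
This function tends to infinity at points of $Y\setminus Y^\circ$, and $\nu\le|\mathcal S_Y|+4h_Y/\varepsilon$. So it is proper on $Y^\circ/\Gamma_Y$, by Lemma 2 and (Pr). Its zero set is $K_Y=K\cap Y^\circ$. Elsewhere it strictly increases along the flow, because the element $z$ of Lemma 7 is not in $\mathcal S_Y$.

Lemma 8, with $a=0$ and $c$ small, gives a core $N_Y\subset Y^\circ$ that contains $K_Y$ and lies in its $r$-neighbourhood. It is an equivariant deformation retract of $Y^\circ$. Hence $K_Y$ meets every component of $Y^\circ$. In particular $K_\Omega\ne\emptyset$, and Lemma 2 proves **B(1)**.

### Nets

Take one stratum $Y$ from each $\Gamma$-orbit. Let $P_Y\subset K_Y$ be a set of representatives of a maximal $r$-separated subset of $K_Y/\Gamma_Y$. The $2r$-balls about $\Gamma_YP_Y$ cover $N_Y$. We claim that
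$$\sum_Y|P_Y|\le C\operatorname{vol}M.\tag{4}$$
Indeed, lift the balls covering $K/\Gamma$ to $\Omega$. Translate each pair $(x,Y)$, with $x\in P_Y$, so that the point lies in one of these balls. Each ball meets at most $2^{n+1}$ strata. Translated points belonging to the same translated stratum are $r$-separated. So (Be) gives (4).

Let $A_Y=\langle\mathcal S_Y\rangle$, an abelian normal subgroup of $\Gamma_Y$. For $x\in P_Y$,
$$\#\{(x',gA_Y):x'\in P_Y,\ g\in\Gamma_Y,\ d(x,gx')\le18r\}\le C.\tag{5}$$
Packing bounds the number of points $x'$. Fix $x'$ and one corresponding element $g_0$. The elements $g_0^{-1}g$ move $x'$ by at most $36r$. If two distinct ones lie in the same class of Lemma 1(b), then $g^{-1}g'\in\mathcal S_Y$, because $x'\in K_Y$. This proves (5).

### Generators

Call the components of $\Omega^\circ$ *chambers*. Call the components of the sets $Y^\circ$ of codimension one *walls*. Each wall adjoins two chambers. The union of the chambers and walls is connected, since its complement is a locally finite union of linear sections of codimension at least two. Each wall contains a translate of a net point, so by (4) there are at most $C\operatorname{vol}M$ orbits of walls.

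Form a graph with vertex set $\Gamma P_\Omega$, joining vertices at distance less than $4r$. The core $N_\Omega$ meets each chamber in a nonempty connected set, so the vertices in that chamber span a connected subgraph. For each orbit of walls, add the orbit of one edge joining the two adjoining chambers.

The resulting graph is connected. By (4) and (5), it has at most $C\operatorname{vol}M$ orbits of vertices and edges. By Lemma 2, its vertex stabilisers have order at most $C$. A group acting on a connected graph is generated by the stabilisers of suitable representatives of the vertex orbits, together with one element for each edge orbit. This proves **B(2)**.

### Betti numbers

Let $\Gamma$ be torsion-free. We first show that for every rank-one local system $\mathcal L$ over $\mathbb F$,
$$\dim H_*(Y^\circ/\Gamma_Y;\mathcal L)\le C|P_Y|.\tag{6}$$

The projections $\pi_\lambda$ of the elements of $\mathcal S_Y$ are positive and commute. Their products split the cone over $Y$ as $\mathcal C_1\oplus\dots\oplus\mathcal C_l$. The group $\Gamma_Y$ permutes the summands, and $A=A_Y$ acts on each by positive scalars. Using Vinberg's characteristic function, put
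$$\omega_j(x)=\Big(\int_{\mathcal C_j^*}e^{-\phi(x)}\,d\phi\Big)^{-1/\dim\mathcal C_j}\qquad(x\in\mathcal C_j).$$
This function is homogeneous of degree one and order-preserving. Linear isomorphisms of cones preserve it up to a constant factor. The map $x\mapsto\big(([x_j])_j,(\log\omega_j(x_j))_j\big)$ identifies
$$Y\cong\mathbb P(\mathcal C_1)\times\dots\times\mathbb P(\mathcal C_l)\times\big(\mathbb R^l/\mathbb R(1,\dots,1)\big).$$

Call a product of open convex subsets of these factors a *box*. The group $\Gamma_Y$ takes boxes to boxes. Nonempty finite intersections of boxes are contractible. The group $A$ acts only on the last factor, by translations. It is free abelian of rank at most $n$, because it acts freely and properly.

Give the last factor the norm $\max_js_j-\min_js_j$, and let $d'$ be the maximum of the distances in the factors. If $\alpha_jx_j\le y_j\le\beta_jx_j$ with optimal constants, then
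$$\alpha_j\le\frac{\omega_j(y_j)}{\omega_j(x_j)}\le\beta_j,\qquad d(x,y)=\log\frac{\max_j\beta_j}{\min_j\alpha_j}.$$
It follows that $d'\le d\le3d'$.

Let $\overline A$ be the real span of the translations in $A$. It has a basis consisting of elements of $\mathcal S_Y$, each of norm at most $3\theta$. So every element of $\overline A$ is within $3n\theta<r$ of $A$. For $x\in P_Y$, the set
$$U(x)=\overline A\cdot B_{d'}(x,2r)$$
is therefore an $A$-invariant box. It contains $B(x,2r)\cap Y$ and lies in the $9r$-neighbourhood of $Ax$.

Let $U$ be the union of the boxes $gU(x)$, indexed by $(x,gA)\in P_Y\times\Gamma_Y/A$. Then $N_Y\subset U\subset Y^\circ$, so the homology of $U/\Gamma_Y$ surjects onto that of $Y^\circ/\Gamma_Y$.

Consider the equivariant Mayer–Vietoris spectral sequence of this cover, which converges to $H_*(U/\Gamma_Y;\mathcal L)$ (see [Br, Chapter VII]). Every ordered tuple of indices has stabiliser $A$. So $E^1_{pq}$ has one summand $H_q(A;\mathcal L)$ for each orbit of ordered $(p+1)$-tuples whose boxes have a common point. By (5), there are at most $C^p|P_Y|$ such orbits. Each summand has dimension at most $2^n$. Summing over $p+q\le n$ proves (6).

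Finally, filter $M$ by the closed images $M_k$ of the strata of dimension at most $k$. The difference $M_k\setminus M_{k-1}$ is the disjoint union of the $k$-dimensional manifolds $Y^\circ/\Gamma_Y$. Let $\mathcal O$ be the orientation system of $M$ over $\mathbb F$. The exact sequences for compactly supported cohomology give
$$\dim H_c^*(M;\mathcal O)\le\sum_Y\dim H_c^*(Y^\circ/\Gamma_Y;\mathcal O).$$
Apply Poincaré duality on both sides, then (6) and (4). This proves **B(3)**. ∎

## 8. Proof of Theorem C

Let $\Sigma$ be the image of $\bigcup_{\gamma\in\mathcal S}Y_\gamma$, so that $M\setminus\Sigma=\Omega^\circ/\Gamma$. By (4) and (Pr), it is a union of at most $C\operatorname{vol}M$ properly immersed manifolds $Y/\Gamma_Y$. Each stratum $Y\ne\Omega$ is a join: otherwise $l=1$ above, and the elements of $\mathcal S_Y$ would fix $Y$ pointwise.

Put $s=\min(\varepsilon,\inf_{\gamma\in\Delta}d_\gamma)$. This is a $2$-Lipschitz function on $M$, nonincreasing along the flow. By Lemma 2 and (3), the set $\{s\ge\varepsilon/2\}$ is compact, misses $\Sigma$, and has injectivity radius at least some $\iota=\iota(n)>0$.

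Given $\varepsilon/2\le b<b'<\varepsilon$, apply Lemma 8 on $M\setminus\Sigma$ to $\varepsilon-s+\eta h_\Omega$, with $\eta>0$ small. We get a core $N$ with
$$\{s\ge b'\}\subset\operatorname{int}N,\qquad N\subset\{s>b\}.\tag{7}$$
It contains the nonempty set $K_\Omega/\Gamma$. This proves **C(1)**. Note also that two cores $N_1\subset\operatorname{int}N_2$ differ by a product cobordism, since their boundaries are cross-sections of the same trajectories.

For C(2) we use a chart comparison in the style of Cheeger's finiteness theorem, followed by the infinite repetition argument of Mazur and Stallings.

### Finite records

Put $\rho=10^{-4}\min(\varepsilon,\iota)$. Choose a maximal $\rho$-separated set $x_1,\dots,x_k$ in $\{s\ge\varepsilon/2\}$. Then $k\le Cv$. Call $i$ and $j$ *adjacent* if $d(x_i,x_j)\le10\rho$. This graph has degree at most $C$.

Choose a Benzécri chart at a lift of each $x_i$, with image domain $\Omega_i$. For adjacent $i,j$, let $g_{ij}$ be the unimodular, cone-preserving transition matrix from chart $j$ to chart $i$. These matrices lie in a compact set depending only on $n$. This follows as in (2), because the norms $\|\cdot\|_{x_i}$ are uniformly equivalent to the Euclidean norm in these charts.

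Record the graph. Also record the domains $\Omega_i$ (in the Hausdorff metric), the matrices $g_{ij}$ and the numbers $s(x_i)$, each to a precision $\tau=\tau(n)<\rho$ chosen below. There are at most $(k+1)^{Ck}$ graphs on $k$ vertices, and at most $C^k$ choices of the other data for each. So there are at most $v^{Cv}$ records.

### Comparing manifolds with the same record

Suppose $M$ and $M'$ have the same record. Choose a smooth partition of unity $(\chi_j)$ on $\bigcup B(x_i,3\rho)$, with $\chi_j$ supported in $B(x_j,4\rho)$ and with first derivatives bounded by $C$ in the charts. On $B(x_i,3\rho)$, using chart $i$ in both manifolds, define
$$F[w]=\Big[\sum_j\chi_j([w])\,g'_{ij}g_{ij}^{-1}w\Big].$$
The cocycle identities for the transition matrices show that these formulas agree on overlaps.

As $\tau\to0$, the map $F$ tends to the identity in $C^1$ in every chart, and the two Hilbert metrics become arbitrarily close there. Both statements are uniform in $M$ and $M'$. So for small $\tau(n)$, the map $F$ embeds each convex ball $B(x_i,3\rho)$, and
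$$B(x_i',\rho)\subset F(B(x_i,2\rho))\subset B(x_i',3\rho).$$

Suppose $F(x)=F(y)$ with $x\in B(x_i,2\rho)$ and $y\in B(x_j,2\rho)$. Then $i$ and $j$ are adjacent. Since $g_{ij}$ is close to $g'_{ij}$, the points $x$ and $y$ are close in chart $i$. For small $\tau$ this gives $y\in B(x_i,3\rho)$, so $x=y$.

Thus $F$ restricts to a diffeomorphism from $\bigcup B(x_i,2\rho)\supset\{s\ge\varepsilon/2\}$ onto an open set containing $\{s'\ge\varepsilon/2\}$. Moreover $|s'\circ F-s|\le11\rho<\varepsilon/100$.

### Extending over the collars

Identify these open sets by $F$. Use (7) with $b/\varepsilon=0.9,\ 0.8,\ 0.7,\ 0.6$ and $b'=b+\varepsilon/20$, alternately in $M$ and $M'$. This gives cores
$$N_1\subset N_1'\subset N_2\subset N_2',$$
each in the interior of the next. Let $T_1,T_2,T_3$ be the successive cobordisms between their boundaries.

Both $T_1T_2$ and $T_2T_3$ are products. So, in the category of cobordisms up to diffeomorphism relative to the boundary, $T_2$ has a left and a right inverse. Hence $T_2$ is invertible, and so is $T_1$. Regrouping an infinite concatenation gives
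$$M\setminus\Sigma\cong N_1(T_1T_1^{-1})(T_1T_1^{-1})\cdots=(N_1T_1)(T_1^{-1}T_1)(T_1^{-1}T_1)\cdots\cong M'\setminus\Sigma'.$$
This proves **C(2)**. ∎
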